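\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vk}{\mathbf{k}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\ninv}{\mathrm{ninv}}
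\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{On boundedness of Fano adjoint foliated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Borisov--Alexeev--Borisov boundedness statement for adjoint foliated structures in every dimension and rank, with no algebraic integrability assumption. We show that a variety carrying a klt Fano adjoint foliated structure is of Fano type, with control of its log discrepancies. The main tool is a divisorial refinement of the pseudo-effectivity theorem of Campana and P\u{a}un.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\mathbb{C}$. Our terminology is fixed in Section \ref{sec prelim}.

To a foliation $\cF$ on a normal projective variety $X$ and a number $t\in[0,1]$ one attaches the divisor $tK_\cF+(1-t)K_X$. Allowing also a boundary $B$ and a nef part $\bM$, one obtains an \emph{adjoint foliated structure} $\fA=(X,\cF,B,\bM,t)$, with canonical divisor
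$$K_\fA=tK_\cF+(1-t)K_X+B+\bM_X.$$
For $t<1$ these objects are expected to behave like varieties \cite{CHL25}. Birkar \cite{Birkar} proved the Borisov--Alexeev--Borisov conjecture, that $\epsilon$-lc Fano varieties of given dimension are bounded. So one is led to the following question.

\begin{ques}[Foliated BAB]\label{ques}
Are the $n$-dimensional foliated varieties $(X,\cF)$ which carry an $\epsilon$-lc adjoint foliated structure $\fA$ with $t\geq\epsilon$ and $-K_\fA$ ample bounded?
\end{ques}

The answer is known to be yes when the leaves of $\cF$ are algebraic \cite{CHL25}. Our main theorem answers the question for all foliations.

\begin{thm}\label{thm main}
Fix an integer $n>0$ and $\epsilon>0$. Consider the $n$-dimensional $\epsilon$-lc adjoint foliated structures $\fA=(X,\cF,B,\bM,t)$ with $-K_\fA$ nef and big. Then
\begin{itemize}
\item[(i)] the varieties $X$ form a bounded family;
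\item[(ii)] the foliated varieties $(X,\cF)$ with $t\geq\epsilon$ form a bounded family.
\end{itemize}
\end{thm}

In particular, \cite[Theorem B]{CHL25} holds without algebraic integrability.

\begin{cor}\label{cor}
Fix $n$ and $\epsilon>0$. The pairs $(X,\cF)$ such that $X$ is an $\epsilon$-lc projective $n$-fold, $\cF$ is a log canonical foliation, and $-(tK_\cF+(1-t)K_X)$ is ample for some $t\in[\epsilon,1-\epsilon]$, form a bounded family.
\end{cor}

We reduce Theorem \ref{thm main} to Birkar's theorem by the next result. It makes no separate assumption on the singularities of $X$, and $K_X$ need not be $\bQ$-Cartier.

\begin{thm}\label{thm FT}
Let $\fA$ be a klt adjoint foliated structure on $X$ with $-K_\fA$ nef and big. Then $X$ is of Fano type. If $\fA$ is $\epsilon$-lc and $0<\epsilon'<\epsilon$, then there is an $\epsilon'$-lc pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample.
\end{thm}

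The proof rests on a statement about arbitrarily singular foliations on smooth varieties. Here $\sigma_E$ is Nakayama's asymptotic order of vanishing, and $\Delta^{\ninv}$ is the part of $\Delta$ that is not $\cF$-invariant.

\begin{thm}\label{thm sigma}
Let $(Y,\Delta)$ be a projective log smooth pair with coefficients in $[0,1]\cap\bQ$, let $E$ be a component of $\lfloor\Delta\rfloor$, and let $P$ be a nef $\bR$-divisor. Assume that $K_Y+\Delta+P$ is pseudo-effective and $\sigma_E(K_Y+\Delta+P)=0$. Then for every foliation $\cF$ on $Y$,
$$\sigma_E(K_\cF+\Delta^{\ninv}+P)=0.$$
\end{thm}

\subsection{Historical remarks}
Adjoint divisors of foliations on surfaces were studied by Pereira--Svaldi \cite{PS} and Spicer--Svaldi \cite{SS}. For algebraically integrable foliations, Cascini, Han, Liu, Meng, Spicer, Svaldi, and Xie \cite[Theorems B and C]{CHL25} proved boundedness by first showing that $X$ is of Fano type and then applying \cite{Birkar}. We follow the same two steps. They expected the first step to hold for all foliations, and Theorem \ref{thm FT} confirms this for $t<1$.

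Beyond algebraic leaves, Spicer--Tasin \cite{ST} treated rank one foliations on log homogeneous varieties. Mascharak--Vassiliadis \cite[Theorem 1.4]{MV} proved a version of Theorem \ref{thm FT} for corank one foliations on $\bQ$-factorial threefolds. These works use a foliated Minimal Model Program. We need neither such a program nor resolution of singularities of foliations.

The divisor $K_\cF+\Delta^{\ninv}+P$ in Theorem \ref{thm sigma} is pseudo-effective by Campana--P\u{a}un \cite{CP}, and we use their theorem. The new assertion is that $E$ does not occur in its negative part.

\subsection{Sketch of the proof}
Suppose that $X$ is $\bQ$-factorial and klt, and let $H$ be ample. We decrease $a$ as long as $aH-K_X$ is represented by a klt boundary. By Theorem \ref{thm sigma}, at an lc place $E$ of a boundary in this class, another boundary in the same class gains the log discrepancy $A_\fA(E)$, up to an arbitrarily small error. A theorem of Xu \cite{Xu} makes this gain uniform where we need it. So we can reach $a=0$.

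For Theorem \ref{thm sigma}, we deform to the normal cone of $E$, which replaces $E$ by an invariant divisor $S$. Wronskians along the leaves turn sections of an ample divisor into sections involving $K_\cF$, and they commute with restriction to $S$. Together with the theorem of Campana--P\u{a}un on $S$, this shows that the restricted volume cannot decrease in the direction of $K_\cF+\Delta^{\ninv}+P$, provided that the restricted sections acquire enough poles along finitely many boundary divisors of $S$. The Bott connection supplies these poles.

\section{Preliminaries}\label{sec prelim}
\subsection{Notation and conventions}
For pairs we follow \cite{KM}. We write $A_X$ for the log discrepancy function of $X$. A projective variety $X$ is \emph{of Fano type} if $-(K_X+\Delta)$ is ample for some klt pair $(X,\Delta)$. A \emph{model} of a projective variety is a smooth projective variety with a birational morphism onto it. We often omit pull-backs of divisors from the notation.

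A \emph{foliation} is a saturated subsheaf $\cF\subset T_X$ closed under the Lie bracket, and $K_\cF=-c_1(\cF)$. It induces a foliation $\cF_Y$ on each model $Y$. For a prime divisor $E\subset Y$, put $\iota(E)=0$ if $E$ is invariant and $\iota(E)=1$ otherwise. If $\cF$ has rank $r$, restriction of forms gives a surjection
\begin{equation}\label{eq log}
\Omega^r_Y(\log E)\to\OO_Y(K_{\cF_Y}+\iota(E)E)
\end{equation}
at the generic point of $E$. A set of foliated varieties is \emph{bounded} if its members occur as fibers of a projective family over a base of finite type, equipped with a subsheaf of the relative tangent sheaf.

\begin{thm}[{\cite[Theorem 1.3]{CP}, see also \cite[Theorem 5.3]{ACSS}}]\label{thm CP}
Let $(Y,\Delta)$ be a projective log smooth lc pair, $P$ a nef $\bR$-divisor, and $\cF$ a foliation. If $K_Y+\Delta+P$ is pseudo-effective, so is $K_\cF+\Delta^{\ninv}+P$.
\end{thm}
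The references have $P=0$. The general case follows by approximating $P$ by general ample $\bQ$-divisors.

\subsection{Adjoint foliated structures}
\begin{definition}[cf. \cite{CHL25,MV}]
An \emph{adjoint foliated structure} $\fA=(X,\cF,B,\bM,t)$ consists of a normal projective variety $X$, a foliation $\cF$, an $\bR$-divisor $B\geq0$, a b-divisor $\bM$ defined by a nef $\bR$-divisor on some model, and $t\in[0,1]$, such that $K_\fA$ is $\bR$-Cartier. On a model $\pi:Y\to X$ write
$$tK_{\cF_Y}+(1-t)K_Y+B_Y+\bM_Y=\pi^*K_\fA.$$
The \emph{log discrepancy} of a prime divisor $E\subset Y$ is
$$A_\fA(E)=t\iota(E)+1-t-\mult_EB_Y.$$
We call $\fA$ \emph{klt} (resp. \emph{$\epsilon$-lc}) if $A_\fA(E)>0$ (resp. $\geq\epsilon$) for all $Y$ and $E$.
\end{definition}

If $K_\cF$ is $\bQ$-Cartier, put $A_\cF(E)=\iota(E)+\mult_E(K_{\cF_Y}-\pi^*K_\cF)$. The foliation is \emph{log canonical} if $A_\cF\geq0$. If $X$ is $\bQ$-factorial, the negativity lemma gives an $\bR$-divisor $J\geq0$ on some model such that for all $E$,
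\begin{equation}\label{eq A}
A_\fA(E)=tA_\cF(E)+(1-t)A_X(E)-\ord_E(J).
\end{equation}

\begin{lem}\label{lem compare}
If $X$ is $\bQ$-factorial and klt, then $A_\fA\leq A_X$.
\end{lem}
\begin{proof}
By \eqref{eq A} it suffices to show $A_\cF\leq A_X$, which is a local statement. Under a quasi-\'etale cover both sides are multiplied by the ramification index of the divisor. So we may assume that $\OO_X(K_X-K_\cF)$ is generated by a reflexive $q$-form $\omega$, where $q$ is the corank of $\cF$. Then $A_X(E)-A_\cF(E)$ is the order of $\omega$ along $E$ as a section of $\Omega^q_Y(\log E)$. This is non-negative, because reflexive forms on a klt variety extend to every resolution \cite[Theorem 1.4]{GKKP}.
\end{proof}

\subsection{Asymptotic orders of vanishing}\label{sec orders}
For a big $\bR$-Cartier divisor $L$ and a real valuation $v$, put $\sigma_v(L)=\inf\{v(D)\mid 0\leq D\sim_\bR L\}$. For pseudo-effective $L$, take the limit of $\sigma_v(L+\delta H)$ as $\delta\to0^+$, with $H$ ample. Write $\sigma_E=\sigma_{\ord_E}$. For a prime divisor $E$ on a smooth variety $Y$ we use the following facts (\cite[Chapter III]{Nak}, \cite{ELMNP1}).
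\begin{enumerate}
\item[(S1)] $\sigma_E$ is homogeneous, convex, and lower semicontinuous on the pseudo-effective cone. It vanishes on birational push-forwards of nef classes.
\item[(S2)] If $\pi:Y\to X$ is birational, $C\geq0$ is exceptional, and $\pi^*L+C$ is pseudo-effective, then so is $L$, and $\sigma_E(\pi^*L+C)=\sigma_E(\pi^*L)+\mult_EC$.
\item[(S3)] If $\sigma_E(L)=0$, $H$ is ample, and $L+H$ is a $\bQ$-divisor, then $E$ is not in the stable base locus of $L+H$.
\end{enumerate}

Let $X$ be projective, $\bQ$-factorial, and klt. Let $\cV$ be the set of real valuations $v$ of $\mathbb{C}(X)$ over $\mathbb{C}$ with $A_X(v)\leq1$, with the topology of pointwise convergence. The function $A_X$ is lower semicontinuous, and $v\mapsto v(\fa)$ is continuous for each non-zero ideal sheaf $\fa$ \cite[\S\S4--5]{JM}. On $\cV$ the latter function is bounded by the inverse of the log canonical threshold of $\fa$. Hence $\cV$ is compact.

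\begin{lem}\label{lem cont}
The function $\sigma_v(L)$ is jointly continuous for $v\in\cV$ and $L$ in the big cone. If $L$ is a big $\bQ$-divisor and $\fa_m$ is the base ideal of $|mL|$, then $v(\fa_m)/m\to\sigma_v(L)$ uniformly on $\cV$ along $m=i!$.
\end{lem}
\begin{proof}
For a $\bQ$-divisor, continuity in $v$ follows from \cite[\S6]{JM} applied on a log resolution $Y$, since $A_Y$ is bounded on $\cV$. Uniform convergence is then Dini's theorem. The functions $\sigma_v$, $v\in\cV$, are convex and locally uniformly bounded on the big cone, so they are locally uniformly Lipschitz.
\end{proof}

\subsection{Wronskians}
Let $\cF$ be a foliation of rank $r\geq1$ on a smooth projective $d$-fold $Y$. Outside a subset of codimension two there are \emph{adapted} analytic coordinates $z_1,\dots,z_d$, in which $\cF$ is spanned by $\partial_1,\dots,\partial_r$. We trivialize $K_Y$ by $dz_1\wedge\dots\wedge dz_d$ and $K_\cF$ by $dz_1\wedge\dots\wedge dz_r$. The resulting transition functions of $N=K_\cF-K_Y$ are constant along the leaves. This is the Bott connection.

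For $k\geq1$ put
$$\rho=\binom{k+r}{r},\qquad\kappa=\binom{k+r}{r+1}=\frac{k\rho}{r+1}.$$
Let $L$ be a line bundle, and let $f_i$ be a rational section of $L+j_iN$ for $1\leq i\leq\rho$. The integers $j_i$ may be different. The generalized Wronskian
$$W_k(f_1,\dots,f_\rho)=\det(\partial^\beta f_i)_{\beta\in\bZ_{\geq0}^r,\ |\beta|\leq k,\ 1\leq i\leq\rho}$$
is a rational section of $\rho L+(\sum j_i)N+\kappa K_\cF$. Indeed, the leafwise $k$-jets of $L$ have determinant $\rho L+\kappa K_\cF$, and the transition functions of $N$ commute with the $\partial^\beta$.

\begin{lem}\label{lem W}
\begin{enumerate}
\item Let $D$ be a prime divisor with $\ord_Df_i\geq c_i$. If the $c_i$ are all equal, or if $D$ is invariant, then $\ord_DW_k\geq\sum c_i$.
\item If the $f_i$ are the products of a section $g$ with the monomials of degree $k$ in sections $s_0,\dots,s_r$ of a line bundle, then $W_k$ is a non-zero constant times $g^\rho W_1(s_0,\dots,s_r)^\kappa$.
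\item Fix adapted coordinates and a monomial order. Suppose that each $f_i$ is a power of $z_1$ times a power series, with lowest exponent $\nu(f_i)\in\bZ^d$. If the projections of the $\nu(f_i)$ to the first $r$ coordinates form a translate of $\{\beta\in\bZ^r_{\geq0}\mid|\beta|\leq k\}$, then $W_k\neq0$, and its lowest exponent is $\sum\nu(f_i)-\kappa(1,\dots,1,0,\dots,0)$, with $r$ entries equal to $1$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $W_k(gf_1,\dots,gf_\rho)=g^\rho W_k(f_1,\dots,f_\rho)$. Also, an invariant divisor has at a general point an equation that is constant along the leaves. These two facts give (1). For (2), assume $g=s_0=1$. Both sides vanish unless $s_1,\dots,s_r$ are coordinates on the leaves at a general point, and in those coordinates the matrix is triangular. For (3), the coefficient of the stated monomial is a non-zero multiple of the determinant obtained by evaluating a basis of the polynomials of degree at most $k$ on the translated simplex. No non-zero polynomial of degree at most $k$ vanishes on that set.
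\end{proof}

\section{Non-vanishing along boundary divisors}\label{sec sigma}
This section is devoted to Theorem \ref{thm sigma}. The case $\cF=0$ is trivial, so let $\cF$ have rank $r\geq1$. Put $d=\dim Y$. Take a $\bQ$-divisor $M_0$ with $M_0-P$ ample. By (S3), $E$ is not in the stable base locus of $K_Y+\Delta+M_0$. The divisor
$$G_0=K_\cF+\Delta^{\ninv}+M_0$$
is pseudo-effective by Theorem \ref{thm CP}. By (S1) it suffices to prove $\sigma_E(G_0)=0$.

\subsection{The restricted algebra}
Let $Z$ be the blow-up of $Y\times\bP^1$ along $E\times\{0\}$, with projection $\phi:Z\to Y$ and exceptional divisor $S$. The fiber over $0$ is $S+Y_0$, where $Y_0\cong Y$. Let $\cF_Z$ be the rank $r$ foliation which is $\cF$ on the general fiber of $Z\to\bP^1$. Let $\Gamma$ be the strict transform of $\Delta\times\bP^1$. Then
$$K_{Z/\bP^1}+\Gamma=\phi^*(K_Y+\Delta),\qquad K_{\cF_Z}+\Gamma^{\ninv}=\phi^*(K_\cF+\Delta^{\ninv}).$$
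To check the second formula along $S$, write $z=\zeta w$, where $z$ is an adapted coordinate defining $E$ and $\zeta$ is the coordinate of $\bP^1$. This gives $K_{\cF_Z}=\phi^*K_\cF+\iota(E)S$. The divisor $S$ is invariant, so $\cF_Z$ restricts to a rank $r$ foliation $\cG$ on $S$.

For $H_0$ sufficiently ample on $Y$, the divisor $H_Z=\phi^*H_0+2Z_\infty-S$ is ample, where $Z_\infty$ is the fiber over $\infty$. Fix a rational $\delta>0$, put $M=\phi^*M_0+\delta H_Z$, and choose $q$ with $qM$ Cartier. Let $\vm,\vk,\vf$ be the standard basis of $\bR^3$, and put $\vn=\vf-\vk$. For $x\in\bR^3$ define
$$L_x=x_1M+x_2(K_{Z/\bP^1}+\Gamma)+x_3(K_{\cF_Z}+\Gamma^{\ninv}).$$
For $x\in\Lambda=q\bZ\times\bZ^2$, let $R_x$ be the restriction of $H^0(Z,\lfloor L_x\rfloor)$ to $S$.

At the generic point of $S$, the bundles $K_{Z/\bP^1}$ and $K_{\cF_Z}$ restrict to $K_S$ and $K_\cG$. So on each model $S'$ of $S$ we regard $f\in R_x$ as a rational section of $x_1M+x_2K_{S'}+x_3K_{\cG_{S'}}$. Orders of $f$ along divisors are always taken in this sense. The following properties hold.
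\begin{enumerate}
\item[(R1)] $R_xR_{x'}\subset R_{x+x'}$. On each model, the poles of $f\in R_x$ are bounded by $\|x\|$ times a fixed divisor.
\item[(R2)] Given $x\in\Lambda$, we have $R_{m\vm}=H^0(S,mM)$ and $R_{x+m\vm}\neq0$ for all large $m\in q\bZ$.
\item[(R3)] If $f_i\in R_{x+j_i\vn}$, their Wronskian for $\cG$ lies in $R_{\rho x+(\sum j_i)\vn+\kappa\vf}$. If $f_i\in R_x$, their Wronskian for $T_S$ lies in $R_{\rho x+\kappa\vk}$, where now $\rho$ and $\kappa$ are formed with $d$ in place of $r$.
\item[(R4)] For some $m_0>0$ there is a non-zero $\eta\in R_{m_0(\vm+\vk)}$ whose polar divisor on $S$ has simple normal crossing support and coefficients less than $m_0$.
\end{enumerate}
Properties (R1) and (R2) are clear. For (R3), lift the $f_i$ to $Z$ and take the Wronskian for $\cF_Z$, or for the foliation by fibers, in adapted coordinates $(z_1,\dots,z_d,\zeta)$. These exist in codimension one. Along a non-invariant component of $\Gamma$, the permitted pole order does not depend on $j_i$. So Lemma \ref{lem W}(1) gives the required bound on poles, and the construction commutes with restriction to $S$.

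For (R4), pull back a section of $m_0(K_Y+\Delta+M_0)$ that does not vanish on $E$. Multiply it by a section of $m_0\delta H_Z$ that vanishes on $\Gamma$ and $Y_0$ but not on $S$. Then use $K_{Z/\bP^1}|_S=K_S+Y_0|_S$.

By (R4) and \cite[Proposition 2.36]{KM}, there is a model $S_0$ on which the polar divisor of $\eta$ is $m_0\Delta_0$, where $\Delta_0$ has smooth disjoint components and coefficients less than $1$. The pair $(S_0,\Delta_0)$ is canonical, so $\eta$ has no further poles on higher models. Write
$$\Delta_0^{\ninv}=\sum_{i=1}^lb_iD_i,\qquad b_i=-\ord_{D_i}(\eta)/m_0\in(0,1).$$
By Theorem \ref{thm CP}, on every model $S'$ of $S_0$,
\begin{equation}\label{eq psef}
K_{\cG_{S'}}+\sum b_iD_{i,S'}+M\quad\text{is pseudo-effective},
\end{equation}
where $D_{i,S'}$ is the strict transform. (If the strict transform of $\Delta_0$ is singular, apply the theorem on a higher model and push forward.)

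\subsection{Monotonicity of volumes}
For $y=(x,\lambda)\in\Lambda\times\bZ^l$ put
$$R_y=\{f\in R_x\mid\ord_{D_i}f\geq\lambda_i\text{ for all }i\}.$$
The vectors $(x,\ord_{D_1}f,\dots,\ord_{D_l}f)$ with $0\neq f\in R_x$ form a semigroup, which generates $\Lambda\times\bZ^l$ by (R2). Let $\cC\subset\bR^3\times\bR^l$ be the interior of its convex cone, and let $\cC_0\subset\bR^3$ be the projection of $\cC$. Every rational point of $\cC$ has a multiple in the semigroup. Let $e_1,\dots,e_l$ be the standard basis of $\bR^l$.

For a non-zero finite-dimensional space $U$ of rational sections of a line bundle, let $P(U)$ be its base-point free moving part on a sufficiently high model. Then $P(UU')=P(U)+P(U')$, and $P(U')-P(U)$ is an effective class if $U\subset U'$.

Let $y\in\cC$ be rational. Then $y-c\vm\in\cC$ for some rational $c>0$. So for divisible $m$, the space $R_{my}$ contains a non-zero multiple of $H^0(S,mcM)$. In particular it defines a birational map. By Fujita approximation for graded linear series \cite[Theorem 3.5]{LM},
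$$V(y):=\lim_m\frac{d!\dim R_{my}}{m^d}=\lim_m\frac{P(R_{my})^d}{m^d}=\sup_m\frac{P(R_{my})^d}{m^d}>0,$$
with limits along $m=i!$. By the Khovanskii--Teissier inequalities, $V^{1/d}$ extends to a homogeneous concave function on $\cC$. Thus $V$ is locally Lipschitz, and its one-sided derivative $\partial_\xi V(y)$ is finite and superadditive in $\xi$. The spaces $R_x$ define in the same way a function $V_0$ on $\cC_0$, which is the restricted volume of $L_x$ along $S$.

\begin{lem}\label{lem mono}
The function $V$ is non-decreasing on $\cC$ in the direction $\xi=\vm+\vf-\sum b_ie_i$.
\end{lem}
\begin{proof}
By concavity and continuity, it suffices to show $\partial_\xi V(y)\geq0$ at a rational point $y=(x,\lambda)$. Put $P_m=P(R_{my})/m$. By (R1) these classes are bounded above by a fixed divisor. Fix a non-principal ultrafilter on the sequence $m=i!$. For a divisor $C$ on any model, set
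$$\alpha(C)=\lim_mP_m^{d-1}\cdot C.$$
Then $\alpha$ is linear, invariant under pull-back, and non-negative on pseudo-effective divisors. From $V(y+\tau\vm)\geq(P_m+\tau M)^d$ we get
\begin{equation}\label{eq dm}
\partial_{\vm}V(y)\geq d\,\alpha(M).
\end{equation}

\emph{Step 1. On every sufficiently high model $S'$,}
\begin{equation}\label{eq de}
\partial_{-e_i}V(y)\geq d\,\alpha(D_{i,S'}).
\end{equation}
Take a rational $c>0$ with $y-ce_i\in\cC$, and a section $f$ whose degree and orders are exactly $m_1(y-ce_i)$ for some $m_1>0$. By (R1) there is a $\bQ$-divisor $\Theta$ on $S_0$, with coefficient $-\lambda_i$ along $D_i$, such that $\Div(g)+m\Theta\geq0$ for all $m$ and all non-zero $g\in R_{my}$. On a high model $S'$, the pull-back of $\Div(f)/m_1+\Theta$ is $C^+-C^-$, with $C^\pm\geq0$ having disjoint supports. We have $C^-\geq cD_{i,S'}$.

Let $U\subset R_{m(y-ce_i)}$ be spanned by $R_{my}$ and $f^{m/m_1}$, and put $P'=P(U)/m$. Comparing fixed parts shows that $P'-P_m-C^-$ is $\bQ$-effective. So for rational $\tau\in(0,1)$,
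\begin{align*}
V(y-\tau ce_i)&\geq((1-\tau)P_m+\tau P')^d\\
&\geq(1-\tau)^dP_m^d+d\tau(1-\tau)^{d-1}P_m^{d-1}\cdot(P_m+C^-).
\end{align*}
Letting $m\to\infty$ and then $\tau\to0$ gives \eqref{eq de}.

\emph{Step 2. Let $S'$ be a model. Let $\pi:S''\to S'$ be a model on which the image of $\pi^*\Omega^r_{S'}\to\pi^*\OO(K_{\cG_{S'}})$ is a line bundle $\OO(\widehat K)$. Then}
\begin{equation}\label{eq df}
\partial_{\vf}V(y)\geq d\,\alpha(\widehat K),\qquad\partial_{\vk}V(y)\geq d\,\alpha(K_{S'}).
\end{equation}
We prove the first inequality. The proof of the second is the same, with $T_S$ in place of $\cG$. Let $H$ be very ample on $S'$. Its sections generate $1$-jets. Hence the Wronskians $W_1(s_0,\dots,s_r)$ with $s_j\in H^0(S',H)$ span a space with moving part $H'=(r+1)H+\widehat K$.

Since $P_m$ dominates a fixed positive multiple of $M$, there is a rational $c>0$ such that $P_m-cH$ is big for all divisible $m$. Fix $m$ and a small rational $\tau\in(0,c)$. For divisible $p$, put
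$$U_p=H^0(p(P_m-\tau H)),\qquad Q_p=P(U_p)/p.$$
Siu's inequality and Fujita approximation \cite[Theorems 2.2.15 and 11.4.4]{Laz} give
$$\lim_pQ_p^d\geq P_m^d-d\tau P_m^{d-1}\cdot H.$$
Moreover $Q_p-(1-\tau/c)P_m$ is $\bQ$-effective, because
$$P_m-\tau H=(1-\tau/c)P_m+(\tau/c)(P_m-cH).$$

The section ring of $mP_m$ is finite and birational over the subring generated by $R_{my}$. Taking an element of the conductor, we find $m'$ and $0\neq h\in R_{m'y}$ with $h\cdot H^0(pP_m)\subset R_{(p+m')y}$ for all $p$ divisible by $m$. Put $k=p\tau$. By (R3) and Lemma \ref{lem W}(1)(2),
$$(hg)^\rho\,W_1(s_0,\dots,s_r)^\kappa\in R_{\rho(p+m')y+\kappa\vf}$$
for all $g\in U_p$ and $s_j\in H^0(S',H)$. These sections span a space with moving part $\rho pQ_p+\kappa H'$. Dividing by $\rho p$, we obtain
\begin{align*}
V\Big(\big(1+\tfrac{m'}{p}\big)y+\tfrac{\tau}{r+1}\vf\Big)&\geq\Big(Q_p+\tfrac{\tau}{r+1}H'\Big)^d\\
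&\geq Q_p^d+\tfrac{d\tau}{r+1}\big(1-\tfrac\tau c\big)^{d-1}P_m^{d-1}\cdot H'.
\end{align*}
Let $p\to\infty$, then $m\to\infty$, then $\tau\to0$. This gives
$$\partial_{\vf}V(y)\geq d\,\alpha(H'-(r+1)H)=d\,\alpha(\widehat K).$$

\emph{Step 3.} The numbers $\alpha(K_{S'})$ do not decrease on passing to higher models, and they are bounded above by \eqref{eq df}. Given $\varepsilon>0$, choose a model $S'$ of $S_0$ such that $\alpha(K_{S'})$ is within $\varepsilon$ of the supremum and \eqref{eq de} holds for all $i$ on every model of $S'$. Take $S''$ as in Step 2. The Jacobian of $\pi$ annihilates $\Omega^r_{S''}/\pi^*\Omega^r_{S'}$, so $\widehat K-K_{\cG_{S''}}+K_{S''/S'}$ is effective. By \eqref{eq psef}--\eqref{eq df},
$$\tfrac1d\,\partial_\xi V(y)\geq\alpha\Big(M+K_{\cG_{S''}}+\sum b_iD_{i,S''}\Big)-\varepsilon\geq-\varepsilon.$$
As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

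\subsection{Poles along the boundary}
Fix $i$. Since $D_i$ is not invariant, at a general point of $D_i$ there are coordinates adapted to $\cG$ with $D_i=\{z_1=0\}$. Order monomials first by the exponent of $z_1$, then by total degree, and then lexicographically. Let $\nu(f)\in\bZ^d$ be the lowest exponent of $f$, so that $\nu_1=\ord_{D_i}$. The semigroup
$$\Sigma_i=\{(x,\nu(f))\mid0\neq f\in R_x\}$$
generates $\Lambda\times\bZ^d$. This follows from (R2), since each $z_j$ is the lowest monomial of a rational function. By (R1), $\|\nu(f)\|$ is bounded by a constant times $\|x\|$.

Let $\overline\Sigma_i$ be the closed convex cone spanned by $\Sigma_i$. Its fiber $O_i(x)\subset\bR^d$ over $x\in\cC_0$ is a convex body, the Okounkov body of \cite{LM,KK}. Define
$$\sigma_i(x)=\min_{O_i(x)}\nu_1,\qquad w_i(x,a)=d!\cdot\mathrm{vol}_{d-1}\big(O_i(x)\cap\{\nu_1=a\}\big).$$
(If $d=1$, a point has volume $1$.) The function $\sigma_i$ is convex and homogeneous. The function $w_i(x,\cdot)$ is continuous on the closed interval $\nu_1(O_i(x))$.

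The dimension of a subspace of $R_x$ equals the number of values of $\nu$ on its non-zero elements. So raising the required order along $D_i$ imposes at most as many conditions as there are lattice points in the corresponding slab of $O_i(x)$. Passing to the limit, first at rational points and then by continuity, we find for $(x,\lambda)\in\cC$ that
\begin{gather}
\partial_{-e_i}V(x,\lambda)\geq0,\qquad\partial_{e_i}V(x,\lambda)\geq-w_i(x,\lambda_i),\label{eq slab}\\
0\leq V_0(x)-V(x,\lambda)\leq\sum_i\int_{\sigma_i(x)}^{\lambda_i}w_i(x,a)\,da.\label{eq V0}
\end{gather}

\begin{lem}\label{lem pole}
Suppose that $\sigma_i$ is differentiable at $x\in\cC_0$, with differential $\theta$, and that $w_i(x,\sigma_i(x))>0$. Then $\theta(\vm+\vf)\leq-b_i$.
\end{lem}
\begin{proof}
By convexity and homogeneity, $\theta(x)=\sigma_i(x)$ and
\begin{equation}\label{eq support}
\theta(x')\leq\ord_{D_i}f\qquad\text{for all }0\neq f\in R_{x'}.
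\end{equation}
By (R2) we get $\theta(\vm)\leq0$, and taking $f=\eta$ gives $\theta(\vm+\vk)\leq-b_i$. If $\theta(\vn)=0$, we are done. Assume $\theta(\vn)\neq0$. It suffices to prove $\theta(\vf)\leq-1$.

Take a point $o=(x,\sigma_i(x),a)$ in the relative interior of the face of $O_i(x)$ on which $\nu_1$ is minimal. This face has dimension $d-1$. So a linear form supporting $\overline\Sigma_i$ at $o$ does not involve $\nu_2,\dots,\nu_d$, and by differentiability it is a multiple of $\nu_1-\theta$. Thus the tangent cone at $o$ is the half-space $\{\nu_1\geq\theta\}$.

Fix $\varepsilon>0$ and put $u=(1,0,\dots,0)\in\bR^d$. On the compact set
$$T=\Big\{\Big(\frac{\beta_1}{\theta(\vn)}\vn,\ \beta+\varepsilon u\Big)\ \Big|\ \beta\in[0,1]^r\times\{0\}^{d-r}\Big\}$$
we have $\nu_1-\theta=\varepsilon$. Hence $o+\tau T$ lies in the interior of $\overline\Sigma_i$ for some $\tau>0$. For large $m$, put $k=\lfloor m\tau\rfloor$, and choose $(x',a')\in\Lambda\times\bZ^d$ at bounded distance from $mo+(0,m\tau\varepsilon u)$. The $\rho$ lattice points
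$$\big(x'+\lfloor\beta_1/\theta(\vn)\rfloor\vn,\ a'+\beta\big),\qquad\beta\in\bZ^r_{\geq0}\times\{0\}^{d-r},\quad|\beta|\leq k,$$
lie at bounded distance from $m(o+\tau T)$. A semigroup that generates a lattice contains all sufficiently distant lattice points of any closed subcone of the interior of its cone \cite[Theorem 1.6]{KK}. So these points are the degrees and exponents of sections $f_\beta$.

At each of these points, $\nu_1-\theta=m\tau\varepsilon+O(1)$. By Lemma \ref{lem W}(3), the Wronskian of the $f_\beta$ is non-zero and has order $\sum\nu_1(f_\beta)-\kappa$ along $D_i$. By (R3) and \eqref{eq support},
$$\kappa(1+\theta(\vf))\leq\rho(m\tau\varepsilon+O(1)).$$
Since $\kappa=k\rho/(r+1)$, letting $m\to\infty$ gives $1+\theta(\vf)\leq(r+1)\varepsilon$. Now let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sigma}]
Choose $x_0$ near $\vm$, so that $L_{x_0}$ is ample and $x_0\in\cC_0$, and put $x(s)=x_0+s(\vm+\vf)$ for $s\geq0$. By Fubini's theorem, we may assume that every $\sigma_i$ is differentiable at $x(s)$ for almost all $s$ with $x(s)\in\cC_0$.

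Suppose that $x(s_1)\in\cC_0$. We claim that
\begin{equation}\label{eq grow}
V_0(x(s_1))\geq V_0(x_0)>0.
\end{equation}
Choose an affine map $\lambda^1:[0,s_1]\to\bR^l$ with $(x(s),\lambda^1(s))\in\cC$. A general element of $R_x$ has minimal order along all the $D_i$ at once. Hence $(x,\sigma_1(x),\dots,\sigma_l(x))$ lies in the closure of $\cC$ for every $x\in\cC_0$. For $0<\varepsilon<1$ put
$$\lambda^\varepsilon_i(s)=(1-\varepsilon)\sigma_i(x(s))+\varepsilon\lambda_i^1(s).$$
Then $(x(s),\lambda^\varepsilon(s))$ is a Lipschitz path in $\cC$, with velocity $\xi+\sum(\dot\lambda_i^\varepsilon+b_i)e_i$. By Lemma \ref{lem mono} and \eqref{eq slab}, for almost all $s$,
$$\frac{d}{ds}V(x(s),\lambda^\varepsilon(s))\geq-\sum_i\max\{\dot\lambda_i^\varepsilon(s)+b_i,0\}\;w_i(x(s),\lambda_i^\varepsilon(s)).$$
The right side is uniformly bounded. By Lemma \ref{lem pole}, it tends to $0$ almost everywhere as $\varepsilon\to0$. Integrating and using \eqref{eq V0}, we obtain \eqref{eq grow}.

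Suppose that the ray first leaves $\cC_0$ at $s_*<\infty$. The divisor $L_{x(s_*)}$ is big, because $L_{\vm+\vf}=\phi^*G_0+\delta H_Z$ is big. Its augmented base locus contains $S$, since otherwise $x(s_*)\in\cC_0$. So $S$ is an irreducible component of that locus. By \cite[Theorem 5.7]{ELMNP2}, the restricted volume along such a component tends to $0$ as the class tends to $L_{x(s_*)}$. This contradicts \eqref{eq grow}.

Therefore $\sigma_S(L_{x(s)})=0$ for all $s\geq0$. Letting $s\to\infty$ gives $\sigma_S(\phi^*G_0+\delta H_Z)=0$. A section of a multiple of $\phi^*(G_0+\delta H_0)+2\delta Z_\infty$ has the form $\sum g_j\zeta^j$ with $g_j$ sections on $Y$, and its order along $S$ is $\min_j(\ord_Eg_j+j)$. It follows that $\sigma_E(G_0+\delta H_0)\leq\delta$. Letting $\delta\to0$ gives $\sigma_E(G_0)=0$.
\end{proof}

\section{Lower bound of log canonical thresholds}
In this section $\fA=(X,\cF,B,\bM,t)$ is a klt adjoint foliated structure. We first restate Theorem \ref{thm sigma} in terms of $\fA$.

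Let $\pi:Y\to X$ be a model, and let $(Y,\Delta_Y)$ be a log smooth lc pair with rational coefficients in which every exceptional divisor has coefficient $1$. Put
$$F=t\Delta_Y^{\ninv}+(1-t)\Delta_Y-B_Y.$$
Then $\pi_*F\leq\pi_*\Delta_Y$, and $\mult_EF=A_\fA(E)$ for each component $E$ of $\lfloor\Delta_Y\rfloor$.

\begin{lem}\label{lem adj}
Let $P$ be nef on $Y$ with $K_Y+\Delta_Y+P$ pseudo-effective. Then $\pi^*K_\fA+F+P$ is pseudo-effective. If $E\subset\lfloor\Delta_Y\rfloor$ and $\sigma_E(K_Y+\Delta_Y+P)=0$, then $\sigma_E(\pi^*K_\fA+F+P)=0$.
\end{lem}
\begin{proof}
This divisor equals
$$t(K_{\cF_Y}+\Delta_Y^{\ninv}+P)+(1-t)(K_Y+\Delta_Y+P)+\bM_Y.$$
Apply Theorem \ref{thm CP}, Theorem \ref{thm sigma}, and (S1).
\end{proof}

\begin{lem}\label{lem small}
There is a small projective birational morphism $X_1\to X$ with $X_1$ $\bQ$-factorial and klt.
\end{lem}
\begin{proof}
Take a log resolution $\pi:Y\to X$ with reduced exceptional divisor $\Delta_Y$, and a divisor $\Theta\geq0$ with support $\Delta_Y$ such that $-\Theta$ is $\pi$-ample. For small rational $\delta>0$, the pair $(Y,\Delta_Y-\delta\Theta)$ is klt, and $F-\delta\Theta$ is effective with support $\Delta_Y$. By \cite{BCHM}, this pair has a $\bQ$-factorial good minimal model $X_1$ over $X$.

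Suppose that a component $E$ of $\Delta_Y$ is not contracted on $X_1$. For $H$ sufficiently ample on $X$, the divisor $P=\pi^*H-\delta\Theta$ is ample, and $\sigma_E(K_Y+\Delta_Y+P)=0$. Lemma \ref{lem adj} gives
$$\sigma_E(\pi^*(K_\fA+H)+F-\delta\Theta)=0,$$
contrary to (S2). So $X_1\to X$ is small.
\end{proof}

For the rest of the section, assume that $X$ is $\bQ$-factorial and klt and that $-K_\fA$ is nef and big. Let $\cV$ be as in Subsection \ref{sec orders}.

\begin{lem}\label{lem gain}
Let $(X,\Delta)$ be an lc pair with rational coefficients such that $K_X+\Delta$ is nef. Then $K_\fA+\Delta$ is pseudo-effective, and every lc place $E$ of $(X,\Delta)$ satisfies
$$\sigma_E(\Delta)\leq A_X(E)-A_\fA(E).$$
\end{lem}
\begin{proof}
On a log resolution $\pi:Y\to X$, let $\Delta_Y$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then $K_Y+\Delta_Y-\pi^*(K_X+\Delta)$ is effective, and none of its components is an lc place. Apply Lemma \ref{lem adj} with $P=0$. Pushing forward gives the first assertion.

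For the second, choose $Y$ so that it contains $E$. Then $\sigma_E(F)=0$, because $-K_\fA$ is nef. Write $\pi^*\Delta-F=C^+-C^-$, with $C^\pm\geq0$ and no common component. Then $C^-$ is exceptional, so (S2) gives
$$\sigma_E(\Delta)+\mult_EC^-=\sigma_E(F+C^+)\leq\mult_EC^+.$$
Finally, $\mult_E(C^+-C^-)=A_X(E)-A_\fA(E)$.
\end{proof}

The klt condition does not directly bound $A_\fA/A_X$ away from zero. The next lemma gives such a bound near a quasi-monomial valuation.

\begin{lem}\label{lem uniform}
Let $w\in\cV$ be non-trivial and quasi-monomial. There are $c>0$ and an open neighborhood $\cU\subset\cV$ of $w$ such that $A_\fA(E)\geq cA_X(E)$ whenever $\ord_E/A_X(E)\in\cU$.
\end{lem}
\begin{proof}
On some model, $w$ is monomial in parameters $y_1,\dots,y_p$ at the generic point of its center, with $\bQ$-linearly independent weights. Complete them by units to \'etale coordinates $y_1,\dots,y_n$. For each set $I$ of $\operatorname{rank}\cF$ indices, restrict $\bigwedge_{i\in I}dy_i/y_i$ to $\cF$. If the result is non-zero, let $K_I\sim K_\cF$ be its divisor on $X$. By \eqref{eq log},
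$$A_\cF(E)\geq\max_I(-\ord_EK_I)$$
for every $E$. Equality holds if $\ord_E$ is monomial in $y_1,\dots,y_p$, because then the $dy_i/y_i$ generate $\Omega^1(\log E)$ at the generic point of $E$.

On the cone $\bR^p_{>0}$ of monomial valuations, the order of a $\bQ$-Cartier divisor is a rational piecewise linear function. The weights of $w$ are independent, so near $w$ these functions are linear and a single $I$ attains the maximum. For this $I$, and $J$ as in \eqref{eq A}, put
$$h(v)=-t\,v(K_I)+(1-t)A_X(v)-v(J).$$
Then $h$ is homogeneous and lower semicontinuous, and $h(\ord_E)\leq A_\fA(E)$ for all $E$. Near $w$ in the monomial cone, $h$ is linear, and it is positive at rational points since $\fA$ is klt. Hence $h(w)>0$. Take $c=h(w)/2$ and $\cU=\{h>c\}$.
\end{proof}

\begin{thm}\label{thm lct}
The divisor $-K_X$ is big, and there is a klt pair $(X,\Delta)$ with $\Delta\sim_\bQ-K_X$.
\end{thm}
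\begin{proof}
Fix a very ample divisor $H$, put $L_a=aH-K_X$, and consider
$$I=\{a\geq0\mid L_a\text{ is big and }\max_{v\in\cV}\sigma_v(L_a)<1\}.$$
This set contains all large $a$ and is open in $[0,\infty)$ by Lemma \ref{lem cont}. By the same lemma, for rational $a\in I$, a general member of $|mL_a|$ divided by $m$ is a klt boundary when $m$ is sufficiently divisible. So it suffices to show that $a_0=\inf I$ belongs to $I$, since this forces $a_0=0$.

Put $L=L_{a_0}$. By Lemma \ref{lem gain}, $K_\fA+L_a$ is pseudo-effective for rational $a\in I$. Hence so is $K_\fA+L$, and $L$ is big. Suppose that $a_0\notin I$. Then $\max_\cV\sigma_v(L)=1$, and
$$\cB=\{v\in\cV\mid\sigma_v(L)=1\}$$
is compact and non-empty.

\emph{Step 1. Choice of a valuation.} We use the maximality argument of \cite[\S7]{JM}. Write $v\geq v'$ if $v(\fa)\geq v'(\fa)$ for all ideal sheaves $\fa$. By compactness and Zorn's lemma, $\cB$ has a maximal element $w$. Let $\fa_m(w)$ be the ideal of functions of $w$-value at least $m$. Then $v\geq w$ if and only if $v(\fa_m(w))\geq m$ for all $m$.

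The graded sequence $\fa_\bullet(w)$ has log canonical threshold at most $A_X(w)\leq1$. By \cite[Theorem 1.1]{Xu}, a finite threshold of a graded sequence on a klt variety is computed by a quasi-monomial valuation. After scaling, this gives a quasi-monomial $w'\geq w$ with $A_X(w')\leq1$. Then $w'\in\cB$, so $w=w'$ is quasi-monomial.

Take $c$ and $\cU$ from Lemma \ref{lem uniform}. The compact sets $\{v\in\cB\mid v(\fa_m(w))\geq m\}$, for $m=i!$, decrease to $\{w\}$. So we may fix $m$ and $\fb=\fa_m(w)$ such that
\begin{equation}\label{eq U}
\{v\in\cB\mid v(\fb)\geq m\}\subset\cU.
\end{equation}

\emph{Step 2. Lc places near $w$.} Let $\delta>0$ be rational and tend to $0$. By Lemma \ref{lem cont}, choose a rational $a\in[a_0,a_0+\delta]$ and an integer $k$ such that the base ideal $\fa$ of $|kL_a|$ satisfies $|v(\fa)/k-\sigma_v(L)|\leq\delta^2$ on $\cV$. Let $\mu$ be the log canonical threshold of $\fa^{1/k}\fb^\delta$, and let $E$ compute it. Then $v_\delta=\ord_E/A_X(E)$ maximizes $v(\fa)/k+\delta v(\fb)$ on $\cV$, with maximum $1/\mu$. Comparing with $w$ gives
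$$\sigma_{v_\delta}(L)+\delta v_\delta(\fb)\geq1+\delta m-2\delta^2.$$
Therefore $\sigma_{v_\delta}(L)\to1$, $\mu\to1$, and $v_\delta(\fb)\geq m-2\delta$. By \eqref{eq U} and compactness, $v_\delta\in\cU$ for small $\delta$.

\emph{Step 3. The contradiction.} Fix $e>0$ with $\fb\otimes\OO_X(eH)$ globally generated. Let $\Delta_1$ and $\Delta_2$ be averages of many general members of $|kL_a|$ and $|\fb\otimes\OO_X(eH)|$. Choose rational $\delta'>0$ tending to $0$ such that $(1-\mu)K_X+\delta'H$ is ample, and a general $\Delta_3\sim_\bQ\delta'H$ with small coefficients. Put
$$\Delta=\mu(\Delta_1/k+\delta\Delta_2)+\Delta_3.$$
Then $(X,\Delta)$ is lc, $E$ is an lc place, and $K_X+\Delta$ is ample. Lemmas \ref{lem gain} and \ref{lem uniform} give $\sigma_{v_\delta}(\Delta)\leq1-c$. But the class of $\Delta$ tends to $L$, so $\sigma_{v_\delta}(\Delta)\to1$ by Lemma \ref{lem cont}. This is a contradiction.
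\end{proof}

\section{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm FT}]
Take $g:X_1\to X$ as in Lemma \ref{lem small}, and pull $\fA$ back to $X_1$. The log discrepancies are unchanged. By Theorem \ref{thm lct}, there is a klt pair $(X_1,\Delta_1)$ with $\Delta_1\sim_\bQ-K_{X_1}$ big. In particular $X_1$ is of Fano type.

Assume first that $\fA$ is $\epsilon$-lc. We improve the choice of $\Delta_1$. By \cite{BCHM}, a $(-K_{X_1})$-MMP ends with a $\bQ$-factorial klt variety $X'$ on which $-K_{X'}$ is semiample. Adding $-K_\fA$ to the nef part of $\fA$ gives a structure with the same log discrepancies and with canonical divisor $0$. Its push-forward to $X'$ again has canonical divisor $0$, and therefore has the same log discrepancies. By Lemma \ref{lem compare},
$$A_{X'}(E)\geq A_\fA(E)\geq\epsilon\qquad\text{for all }E.$$
Fix $\epsilon''\in(\epsilon',\epsilon)$. For a general $\Delta'\sim_\bQ-K_{X'}$ with small coefficients, $(X',\Delta')$ is $\epsilon''$-lc. Its crepant transform on $X_1$ is effective, since the MMP is $(-K_{X_1})$-negative. We take this transform as $\Delta_1$.

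In both the klt and the $\epsilon$-lc case, write $\Delta_1\sim_\bQ g^*H+C$ with $H$ an ample $\bQ$-divisor and $C\geq0$. For small rational $\delta>0$ put $\Delta=g_*((1-\delta)\Delta_1+\delta C)$. Then $-(K_X+\Delta)\sim_\bQ\delta H$ is ample, and $(X,\Delta)$ is klt, respectively $\epsilon'$-lc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
By Theorem \ref{thm FT}, each $X$ carries an $(\epsilon/2)$-lc pair with ample anti-log canonical divisor. In fixed dimension such varieties are bounded by \cite[Theorem 1.1]{Birkar}. This proves (i).

By (i), we may choose very ample divisors $H$ such that the polarized varieties $(X,H)$ and the sheaves $T_X$ form bounded families. In particular $K_X\cdot H^{n-1}$ is bounded. The divisors $-K_\fA$, $B$, and $\bM_X$ have non-negative degree, so
$$t\,K_\cF\cdot H^{n-1}\leq-(1-t)K_X\cdot H^{n-1}.$$
If $t\geq\epsilon$, this bounds from above the degree $(K_\cF-K_X)\cdot H^{n-1}$ of $T_X/\cF$. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, the torsion-free quotients of a bounded family of sheaves whose degrees are bounded above form a bounded family. This proves (ii).
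\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The structure $\fA=(X,\cF,0,0,t)$ satisfies $A_\fA=tA_\cF+(1-t)A_X\geq\epsilon^2$, and $t\geq\epsilon^2$. Apply Theorem \ref{thm main}(ii) with $\epsilon^2$ in place of $\epsilon$.
\end{proof}

\end{document}
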